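\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\numberwithin{equation}{section}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\one}{\mathbf 1}
\newcommand{\emp}{\varnothing}

\title{An exotic tensor category generated by a twisted trivalent vertex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The skein theoretic classification of Morrison, Peters and Snyder produced one candidate for a previously unknown tensor category, a twisted trivalent category $\cQ_\omega$ with loop value $-1$, and left its existence open. We prove that $\cQ_\omega$ exists. We also give a finite presentation, prove semisimplicity, and find all the simple objects and fusion rules. The nontrivial simple objects are indexed by the words in two letters, and their dimensions are sixth roots of unity. The Grothendieck ring is free and the Drinfeld center is trivial. The category cannot be built from braided, unitary or fusion categories using products, free products, graded extensions, full subcategories and Galois conjugation. The construction is a state sum on an infinite tree of triangles, and it can be checked entirely by hand.
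\end{abstract}

\maketitle

\section{Introduction}

One reason to classify small skein theories is the hope of meeting a tensor category that nobody has seen before. Such a classification has three steps, well illustrated by Kuperberg's work on $G_2$ \cite{K}. Assumptions on the spaces of diagrams with few boundary points force certain relations. An evaluation algorithm shows that the relations determine at most one category. Finally, one has to show that the relations are consistent. For $G_2$ there is a quantum group which satisfies them. For a new category there is no such help, and the last step is the main difficulty.

Morrison, Peters and Snyder \cite{MPS} carried out this program for categories generated by a trivalent vertex, assuming that $\dim\Hom(\one,X^{\otimes n})$ is bounded by $1,0,1,1,4,11,40$ for $0\le n\le6$. They realized every candidate but one. The exception occurs in the \emph{twisted} case, where rotating the vertex multiplies it by a primitive cube root of unity $\omega$. In that case they showed \cite[\S7]{MPS} that the loop value $d$ appears in the following table, and that there is at most one category for each $\omega$ and $d$.

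\begin{center}
\begin{tabular}{l|c|l|l}
dimensions & $d$ & category & existence\\ \hline
$1,0,1,1,3,\ldots$ & $2$ & twisted $\mathrm{Rep}(S_3)$ & \cite{MPS}\\
$1,0,1,1,4,11,37,\ldots$ & $(3\pm\sqrt{13})/2$ & twisted Haagerup & Ostrik, see \cite{MPS}\\
$1,0,1,1,4,11,39,\ldots$ & $-1$ & $\cQ_\omega$ & Theorem \ref{thm:main}
\end{tabular}
\end{center}

They asked whether $\cQ_\omega$ exists, observed that it could come neither from operator algebras nor from quantum groups, and named the discovery of such categories as a main motivation for their work. We answer their question, and so complete their classification.

\begin{thm}\label{thm:main}
For each primitive cube root of unity $\omega$ there is a twisted trivalent category $\cQ_\omega$ with loop value $-1$ and the following properties.
\begin{enumerate}
\item It is presented by the face relations \eqref{eq:face} and three relations with six boundary points. No quotient by negligible morphisms is needed.
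\item Its additive and idempotent completion $\overline\cQ_\omega$ is semisimple. The simple objects are $\one$ and one object $X_w$ for each word $w$ in the letters $a,b$, with $X_\emp=X$. Duality reverses words, and
\[\dim X_w=-\omega^{\#_a(w)-\#_b(w)}.\]
The fusion graph of $X$ is the graph $\Gamma$ of Figure \ref{fig:graph}.
\item With $r=\sqrt{1-4t-4t^2}$, we have
\[\sum_{n\ge0}\dim\Hom(\one,X^{\otimes n})\,t^n=\frac{1+r}{1+r-2t^2}.\]
These dimensions begin $1,0,1,1,4,11,39,140,533$.
\end{enumerate}
\end{thm}

\begin{figure}[ht]
\begin{tikzpicture}[xscale=1.1,yscale=.9]
\node (s) at (0,0) {$*$}; \node (e) at (0,1) {$\emp$};
\node (a) at (-2,2) {$a$}; \node (b) at (2,2) {$b$};
\node (aa) at (-3,3) {$aa$}; \node (ab) at (-1,3) {$ab$};
\node (ba) at (1,3) {$ba$}; \node (bb) at (3,3) {$bb$};
\draw (s)--(e)--(a)--(b)--(e) (a)--(aa)--(ab)--(a) (b)--(ba)--(bb)--(b);
\foreach \x in {-3,-1,1,3} \node at (\x,3.7) {$\vdots$};
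\end{tikzpicture}
\caption{The graph $\Gamma$. Every vertex except $*$ also carries a loop.}
\label{fig:graph}
\end{figure}

Theorem \ref{thm:fusion} gives all the fusion rules. Theorem \ref{thm:exotic} makes precise the sense in which $\cQ_\omega$ is exotic.

We find the vertex inside a graph planar algebra \cite{J}, and then evaluate the diagrams it generates. This is the strategy of Peters \cite{P} and of Bigelow, Morrison, Peters and Snyder \cite{BMPS}; see also \cite{GMPPS}. The new ingredients are the state sum on $\Gamma$, a vanishing theorem which shows that the six point relations hold everywhere on $\Gamma$ once they hold at $*$, and an evaluation algorithm which lowers the width of a diagram. None of our proofs depends on the computer calculations in \cite{MPS}.

Infinite families of Haagerup--Izumi categories were constructed recently \cite{Hu,GSY}. Those are fusion categories, and by Theorem \ref{thm:exotic} no fusion category contains $\cQ_\omega$ as a full subcategory. A closer relative in appearance is the Delannoy category of Harman, Snowden and Snyder \cite{HSS}, whose simple objects are also indexed by words in two letters (for planar versions see \cite{PD}). That category is symmetric, and its simple objects have dimension $\pm1$.

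\section{Twisted trivalent categories}

Fix a primitive cube root of unity $\omega$. A \emph{diagram} is a planar trivalent graph in a rectangle, with circles allowed, considered up to isotopy. Each vertex has a dot in one of its three corners. Let $\cT$ be the $\mathbb C$-linear pivotal category with objects $X^n=X^{\otimes n}$ whose morphisms are linear combinations of diagrams, read upwards, subject to one relation: moving a dot to the next corner counterclockwise multiplies a diagram by $\omega$. (The opposite convention exchanges $\omega$ and $\bar\omega$.)

\begin{defn}[\cite{MPS}]
A \emph{twisted trivalent category} is a quotient of $\cT$ by a tensor ideal in which $\dim\Hom(\one,X^n)=1,0,1,1$ for $n=0,1,2,3$, and in which all the pairings $\Hom(X^n,\one)\times\Hom(\one,X^n)\to\mathbb C$ are nondegenerate.
\end{defn}

We write $\cap:X^2\to\one$ and $\cup:\one\to X^2$ for the cap and the cup. The \emph{merge} $m:X^2\to X$ and the \emph{split} $s:X\to X^2$ are single vertices with the dot on the left. For a morphism $g$, we write $g_i$ for $g$ with $i-1$ vertical strands on its left and any number on its right. Put
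\[E=\cup\cap,\qquad I=sm,\qquad H=\omega\, m_1s_2=\omega^{-1}m_2s_1 .\]
Thus $H$ consists of two vertical strands joined by a rung, with both dots on the outside. The \emph{face relations} are
\begin{equation}\label{eq:face}
\cap\cup=-1,\quad \cap s=0,\quad ms=1,\quad mH=0,\quad H^2=H+I-1-E .
\end{equation}
They remove faces with $0,1,2,3$ and $4$ sides, and they are the relations of \cite[\S7]{MPS} at $d=-1$. Let $\cA$ be the quotient of $\cT$ by these relations. Rotating them gives $m\cup=0$, $Hs=0$, $\cap H=\cap$ and $H\cup=\cup$.

\section{Small graphs}

Call an internal face \emph{small} if it is a disc bounded by a simple closed curve through at most four vertices. The \emph{pentagon} is a $5$-cycle with five boundary edges.

\begin{lem}\label{lem:small}
A diagram with $n\le5$ boundary points, at most $14$ vertices, and no small face is a forest or the pentagon.
\end{lem}

\begin{proof}
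Take a counterexample $D$ with as few edges as possible, counting circles as edges. If $D$ were disconnected, then either an innermost closed component would be a smaller counterexample, or every component would have between one and four boundary points and so be a tree. Hence $D$ is connected.

Suppose an edge joining two vertices is a bridge. If one of its sides misses the boundary, then cutting it produces a smaller counterexample with one boundary point. Otherwise cutting it produces two smaller diagrams with $n_1+n_2=n+2$ boundary points, where $2\le n_i\le5$. Each contains a vertex and is a tree or the pentagon, so $n_i\ge3$. Then $n_i\le4$, both pieces are trees, and $D$ is a tree. So there is no such bridge.

It follows that every internal face is bounded by a simple closed curve, and that the $n$ boundary edges are attached to a cycle $C$ enclosing the rest of $D$. Let $j$ edges leave $C$ inwards, and let $D$ have $V$ vertices and $N$ internal faces. Euler's formula gives $V=2N+n-2$. Counting the sides of internal faces gives $3V-2n-j\ge5N$. Therefore
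\[N\ge 6-n+j\ge j+1,\qquad 14\ge V\ge 10-n+2j\ge5+2j .\]
So $j\le4$, and by minimality the part of $D$ strictly inside $C$ is a forest. This gives $N\le\max(j,1)$. Hence $j=0$, $N=1$ and $n=5$, and $D$ is the pentagon.
\end{proof}

For $k+l\le5$, let $\cD(k,l)\subset\Hom_\cA(X^k,X^l)$ be the span of the forests, together with the pentagon if $k+l=5$. By the lemma, $\cD(k,l)$ contains every diagram with at most $14$ vertices. Its dimension is at most $1,0,1,1,4,11$ for $k+l=0,\dots,5$. Up to powers of $\omega$, the eleven diagrams spanning $\cD(3,2)$ are
\begin{equation}\label{eq:eleven}
\begin{gathered}
s\cap_1,\quad s\cap_2,\quad m_1,\quad m_2,\quad Em_1,\quad Im_1,\quad Im_2,\\
Hm_1,\quad Hm_2,\quad m_1H_2,\quad Hm_1H_2 .
\end{gathered}
\end{equation}
Their reflections span $\cD(2,3)$. The diagram $m_2H_1$ is the same tree as $m_1H_2$, so the two are proportional.

\section{Diagrams with four boundary points}

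The vertices of $\Gamma$ are a root $*$ and the words in $a,b$. The root is adjacent only to the empty word $\emp$. Each word $w$ is adjacent to itself, and $w,wa,wb$ are pairwise adjacent. We write $\sim$ for adjacency. The \emph{depth} of a vertex is its distance from $*$.

The \emph{upper} neighbors of a word $w$ are $wa$ and $wb$. Its remaining neighbors, other than $w$ itself, are its \emph{lower} neighbors. We identify the letters $a,b$ with the numbers $1,2$, and write $\bar c$ for the letter other than $c$. The numbers $\lambda_c=-\omega^c$ are the roots of $\lambda^2-\lambda+1$.

Define weights by
\[\mu_*=-1,\qquad \mu_\emp=1,\qquad \mu_{wc}=\omega^c\mu_w .\]
For every word $w$ we have $\mu_w^3=1$ and
\begin{equation}\label{eq:weights}
\sum_{y\text{ upper}}\mu_y=\sum_{y\text{ lower}}\mu_y=-\mu_w .
\end{equation}
Define a function $f$ on triples of pairwise adjacent vertices by the rule $f(y,z,x)=\omega f(x,y,z)$ and the values
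\begin{equation}\label{eq:f}
f(y,w,w)=\begin{cases}\mu_w& y\text{ lower},\\ 0&y=w,\\ -\mu_y& y\text{ upper},\end{cases}
\qquad
\begin{aligned} f(w,wa,wb)&=\mu_w,\\ f(w,wb,wa)&=-\mu_w.\end{aligned}
\end{equation}
Among these triples, $f$ vanishes only when all three entries are equal. We set $f=0$ on all other triples.

Let $W_n(x,y)$ be the vector space with basis the walks $(x_0,\dots,x_n)$ from $x$ to $y$. Let $\cG$ be the category in which a morphism $k\to l$ is a family of linear maps $W_k(x,y)\to W_l(x,y)$, one for each pair $x,y$. Concatenation of walks makes $\cG$ monoidal. Set
\begin{align*}
\cap(x,y,z)&=\delta_{xz}\,\mu_y\,(x), & \cup(x)&=\mu_x^{-1}\sum_{y\sim x}(x,y,x),\\
m(x,y,z)&=\mu_yf(x,y,z)\,(x,z), & s(x,z)&=\sum_yf(x,z,y)\,(x,y,z).
\end{align*}
The zigzag identities are immediate. A morphism $R:0\to n$ is a function on closed walks $(x_0,\dots,x_n)$, and its rotation $\rho R=\cap_1R_2\cup$ satisfies
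\begin{equation}\label{eq:rot}
\mu_{x_1}(\rho R)(x_1,\dots,x_n,x_1)=\mu_{x_0}R(x_0,\dots,x_n).
\end{equation}
Thus $\rho^n=1$ and $\cG$ is pivotal. Moreover $\cap_2s_1=m$ and $\cap_1s_2=\omega m$. So these formulas define a pivotal functor $\cT\to\cG$. It sums over colorings of the regions by vertices of $\Gamma$, giving weight $f(x,y,z)$ to a vertex whose regions read $x,y,z$ counterclockwise from the dot. In particular
\begin{equation}\label{eq:H}
H(x,y,z)=\mu_y\sum_{y'}f(x,y,y')f(z,y',y)\,(x,y',z).
\end{equation}

\begin{thm}\label{thm:four}
The face relations hold in $\cG$.
\end{thm}

We deduce this from two propositions.

\begin{prop}[Realization]\label{prop:real}
The first four face relations hold in $\cG$.
\end{prop}

\begin{prop}[Spectrum]\label{prop:spec}
On the common kernel of $E$ and $I$ in $W_2(x,z)$, the operator $H$ is diagonalizable with the following eigenvalues.
\begin{enumerate}
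\item If one of $x,z$ is a lower neighbor of $w$ and the other is $wc$, the eigenvalue is $\lambda_c$.
\item If $x,z$ are distinct adjacent words, the eigenvalues are $\lambda_a,\lambda_b$.
\item If $x=z=w$ is a word, the eigenvalues are $\lambda_a,\lambda_b$, together with a second copy of $\lambda_e$ if $w$ ends in the letter $e$.
\end{enumerate}
In all other cases the common kernel is zero.
\end{prop}

Indeed, by Proposition \ref{prop:real}, $-E$ and $I$ are orthogonal idempotents which commute with $H$, and $H$ acts on their images by $1$ and $0$. The square relation therefore holds on these images. On the common kernel it reads $H^2-H+1=0$, which holds by Proposition \ref{prop:spec}.

\subsection*{Proof of Proposition \ref{prop:real} (Realization)}

Multiplying both $\mu$ and $f$ by a cube root of unity has no effect on the identities we check in this paper. So near a word $w$ we may assume $\mu_w=1$. We then write $0,1,2$ for $w,wa,wb$, so that $\mu_k=\omega^k$. For $x=0,1,2$ respectively, the matrices $f(x,y,z)$, with row $y$ and column $z$, are
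\begin{equation}\label{eq:table}
\begin{pmatrix}0&-\omega^2&-1\\-1&\omega&1\\-\omega&-1&\omega^2\end{pmatrix},\quad
\begin{pmatrix}-\omega&1&-\omega^2\\ \omega^2&0&\omega^2\\ \omega&1&\omega^2\end{pmatrix},\quad
\begin{pmatrix}-\omega^2&\omega^2&\omega\\-\omega&\omega&\omega\\1&1&0\end{pmatrix}.
\end{equation}
The function $\Phi(x,y,z)=f(x,y,z)f(x,z,y)$ is symmetric in all three variables, and for $c=1,2$,
\[\Phi(0,0,c)=\Phi(0,c,c)=\Phi(\bar c,c,c)=\omega^{2c},\qquad \Phi(0,1,2)=-1 .\]
For three distinct pairwise adjacent vertices, \eqref{eq:f} also gives
\begin{equation}\label{eq:corner}
\mu_xf(y,x,x)f(z,x,x)=1 .
\end{equation}

\emph{The circle.} We need $\sum_{y\sim x}\mu_y=-\mu_x$. This is clear at $*$, and elsewhere it follows from \eqref{eq:weights}.

\emph{The monogon.} We need $\sum_y\mu_yf(y,w,w)=0$. The lower neighbors contribute $-1$, and the upper ones contribute $-\omega^2-\omega=1$.

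\emph{The bigon.} We need $\sum_y\mu_y\Phi(x,y,z)=1$ whenever $x\sim z$. For $\{x,z\}=\{*,\emp\}$ there is one term, equal to $1$. For $x=z=w$, the lower neighbors contribute $-1$ and the upper ones contribute $2$. For $\{0,c\}$ the sum is $\omega^{2c}+1-\omega^{2c}$, and for $\{1,2\}$ it is $-1+1+1$. Removing the term $y=w$ from this relation, we see that for each lower neighbor $z$ of $w$,
\begin{equation}\label{eq:lower}
\sum_{y\text{ lower}}\mu_y\Phi(w,y,z)=0 .
\end{equation}

\emph{The triangle.} We need $\sum_k\mu_kf(k,x,y)f(k,y,z)f(k,z,x)=0$, an expression which is cyclically symmetric in $x,y,z$. If $x,y,z$ are distinct, then by \eqref{eq:corner} it equals $f(x,y,z)+f(y,z,x)+f(z,x,y)=0$. Otherwise we may take $x=y=w$, and the sum is $\sum_k\mu_kf(k,w,w)\Phi(k,w,z)$. For $z=w$ the lower and upper neighbors contribute $-1$ and $1$. For $z$ lower the sum vanishes by \eqref{eq:lower}. For $z=wc$ the terms $k=wc$ and $k=w\bar c$ are $-\omega^c$ and $\omega^c$. \qed

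\subsection*{Proof of Proposition \ref{prop:spec} (Spectrum)}

On $W_2(x,z)$, the operator $E$ has rank one if $x=z$, the operator $I$ has rank one if $x\sim z$, and otherwise they vanish. The only nonzero spaces not listed are $W_2(*,*)$, $W_2(*,\emp)$ and $W_2(\emp,*)$. These are one dimensional, so the common kernel is zero there.

(1) The only walk passes through $w$. By \eqref{eq:H} the eigenvalue is $\mu_w\cdot\mu_w\cdot(-\mu_{wc})=\lambda_c$.

(2) The space is three dimensional, and $H$ kills the image of $I$. By \eqref{eq:corner} the diagonal entries of $H$ are $0,0,1$ in some order. The sum of the principal $2\times2$ minors is therefore $-S$, where
\[S=\sum_{0\le y<y'\le2}\mu_y\mu_{y'}\Phi(x,y,y')\Phi(z,y,y').\]
For $\{x,z\}=\{1,2\}$, the pairs $\{0,1\},\{0,2\},\{1,2\}$ contribute $-1,-1,1$. For $\{x,z\}=\{0,c\}$, the pairs $\{0,c\},\{0,\bar c\},\{1,2\}$ contribute $\omega^{2c},-1,-\omega^{2c}$. So $S=-1$, and the characteristic polynomial is $\lambda(\lambda^2-\lambda+1)$.

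(3) Write a vector as $\sum_y\phi(y)(w,y,w)$. Then
\begin{align*}
(H\phi)(w)&=\phi(wa)+\phi(wb)+\textstyle\sum_{y\text{ lower}}\mu_y\phi(y),\\
(H\phi)(wc)&=\omega^{2c}\phi(w)+\phi(wc)-\omega^{2c}\phi(w\bar c),\\
(H\phi)(z)&=\phi(w)+(B\phi)(z)\qquad\text{for $z$ lower},
\end{align*}
where $(B\phi)(z)=\sum_{y\text{ lower}}\Phi(w,y,z)\mu_y\phi(y)$. By \eqref{eq:lower}, $B$ kills constants. Let $\phi_c$ equal $1$ on the lower neighbors, $\lambda_c$ on $w$ and $wc$, and $0$ on $w\bar c$. Substitution gives $H\phi_c=\lambda_c\phi_c$.

If $w$ ends in $e$, then $B$ is a $2\times2$ matrix. In the coordinates of the triangle below $w$, its trace is
\[\Phi(e,0,0)+\omega^{\bar e}\Phi(e,\bar e,\bar e)=\omega^{2e}+1=\lambda_e .\]
So $B$ has an eigenvector with eigenvalue $\lambda_e$. Since $B$ is self-adjoint for the bilinear form $\sum\mu_y\phi(y)\phi'(y)$, this eigenvector is orthogonal to the constants. Its extension by zero is therefore an eigenvector of $H$.

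The vectors we have found are independent, as their values on $wa$ and $wb$ show. They lie in the common kernel because their eigenvalues are not $0$ or $1$. Their number equals its dimension. \qed

\section{Diagrams with five boundary points}

Let $\cV$ be the category of finite dimensional vector spaces graded by the vertices of $\Gamma$. Keeping only the walks which start at the root gives a linear functor
\[F:\cA\to\cV,\qquad F(X^n)_y=W_n(*,y).\]
The matrix entries of a map $F(X^k)\to F(X^l)$ are indexed by the closed walks at $*$ of length $k+l$. Bending a strand around the right side of a diagram only rescales these entries by nonzero numbers. So whether $F$ is injective or surjective on $\Hom(X^k,X^l)$, or on $\cD(k,l)$, depends only on $k+l$.

\begin{prop}\label{prop:five}
For $k+l\le5$, the functor $F$ maps $\cD(k,l)$ isomorphically onto $\Hom_\cV(F(X^k),F(X^l))$.
\end{prop}

\begin{proof}
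The numbers of closed walks at $*$ of lengths $0,\dots,5$ are $1,0,1,1,4,11$, so it suffices to prove surjectivity. This is clear for $k+l\le3$.

The space $F(X^2)$ is a sum of four lines, in degrees $*,\emp,a,b$. On these $H$ has the distinct eigenvalues $1,0,\lambda_a,\lambda_b$. This settles $k+l=4$.

For $g\in\cD(3,2)$, the entries of $F(g)$ are indexed by the walks $(*,\emp,x,y)$ with $x,y\in\{*,\emp,a,b\}$. By Lemma \ref{lem:small}, $\cD(3,2)$ is preserved by $g\mapsto gH_1$ and $g\mapsto Hg$. These operations multiply an entry by the eigenvalue attached to $x$ and to $y$ respectively. So it is enough to find, for each entry, some $g$ for which it is nonzero. We can take $g=m_2$ unless $x=y=\emp$, and in that case we can take $g=s\cap_2$.
\end{proof}

\section{Diagrams with six boundary points}

Let $\cJ\subset\End_\cA(X^3)$ be the span of the composites $gg'$ with $g\in\cD(2,3)$ and $g'\in\cD(3,2)$.

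\begin{thm}\label{thm:six}
There are $j_1,j_2,j_3\in\cJ$ such that the following relations hold in $\cG$:
\begin{equation}\label{eq:six}
\begin{gathered}
H_2H_1=H_1H_2+j_1,\\
m_1H_2s_3=H_1H_2+j_2,\qquad m_3H_2s_1=H_1H_2+j_3 .
\end{gathered}
\end{equation}
\end{thm}

Call a vector in $W_n(x,y)$ \emph{primitive} if it is killed by all the operators $\cap_i$, $m_i$ and $m_iH_{i+1}$. The theorem rests on two propositions.

\begin{prop}[Vanishing]\label{prop:vanish}\mbox{}
\begin{enumerate}
\item Every primitive vector in $W_6(\emp,\emp)$ is zero.
\item Let $R:0\to6$ be a morphism of $\cG$. If every rotation of $R$ is primitive in every $W_6(x,x)$, then $R=0$.
\end{enumerate}
\end{prop}

\begin{prop}[Propagation]\label{prop:propagate}
Let $R$ be a linear combination of diagrams with six boundary points and at most ten vertices. If $F(R)=0$, then $R=0$ in $\cG$.
\end{prop}

To deduce the theorem, consider a vertex $ce$ of depth three. The only walk of length three from the root to it is $(x_0,x_1,x_2,x_3)=(*,\emp,c,ce)$. Each of $H_1H_2$, $H_2H_1$, $m_1H_2s_3$ and $m_3H_2s_1$ multiplies this walk by
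\[\mu_{x_1}f(x_0,x_1,x_1)f(x_2,x_1,x_1)\cdot\mu_{x_2}f(x_1,x_2,x_2)f(x_3,x_2,x_2)=\lambda_c\lambda_e .\]
(In the last two cases, moving the dots contributes $\omega^{\mp3}=1$.) Every vertex of depth at most two occurs in $F(X^2)$. So by Proposition \ref{prop:five}, $F(\cJ)$ consists of all the endomorphisms of $F(X^3)$ which vanish at depth three. We can therefore choose the $j_i$ so that \eqref{eq:six} holds after applying $F$. Proposition \ref{prop:propagate} now gives the theorem.

\subsection*{Proof of Proposition \ref{prop:vanish} (Vanishing)}

We treat both parts together. Let $\psi(x_0,\dots,x_6)$ be the coefficient of a walk, multiplied by $\prod_{i=0}^6\mu_{x_i}$. We display only a segment of the walk, keeping the rest fixed. Primitivity says that for all $x,z,v$,
\begin{gather}
\sum_y\psi(x,y,x)=0,\label{eq:a}\\
\sum_yf(x,y,z)\,\psi(x,y,z)=0,\label{eq:b}\\
\sum_{y,y'}f(v,x,y)f(v,y,y')f(v,y',z)\,\psi(x,y,y',z)=0.\label{eq:c}
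\end{gather}
In part (2) we regard walks as cyclic sequences of six vertices. By \eqref{eq:rot}, these equations then hold at every position around the cycle.

Suppose $\psi\ne0$. Choose a walk $\gamma$ with $\psi(\gamma)\ne0$ for which the sum of the depths of the vertices is least.

First suppose that $\gamma$ visits only $*$ and $\emp$. Equation \eqref{eq:a} rules out the segment $(*,\emp,*)$. Equation \eqref{eq:b} rules out $(*,\emp,\emp)$ and $(\emp,\emp,*)$. Equation \eqref{eq:c} with $v=*$ rules out $(\emp,\emp,\emp,\emp)$. But $\gamma$ must contain one of these segments.

So a deepest vertex of $\gamma$ has the form $wc$. We use the coordinates $0,1,2$ and the table \eqref{eq:table} for the triangle $w,wa,wb$. By minimality we may drop from our equations every walk of smaller total depth than $\gamma$. A maximal run of $\gamma$ in $\{1,2\}$ is either the whole of $\gamma$, or is preceded and followed by $0$. This leaves three cases.

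\emph{Case 1: $\gamma$ contains $(0,c,0)$ with $c\in\{1,2\}$.} Equations \eqref{eq:a} and \eqref{eq:b} give
\[\psi(0,1,0)+\psi(0,2,0)=0,\qquad \psi(0,1,0)+\omega\psi(0,2,0)=0 .\]
Both values vanish, a contradiction.

\emph{Case 2: $\gamma$ contains $(0,c,e,z)$ with $c,e\in\{1,2\}$ and $z\in\{0,1,2\}$.} Write $\psi_{ce}=\psi(0,c,e,z)$. Equation \eqref{eq:b} on the first two steps gives $\psi_{21}=\omega\psi_{11}$ and $\psi_{22}=-\omega\psi_{12}$. With these substitutions, \eqref{eq:c} for $v=0$ becomes
\[(\omega-1)\bigl(f(0,1,z)\psi_{11}+\omega^2f(0,2,z)\psi_{12}\bigr)=0 .\]
We compare this with \eqref{eq:b} on the last two steps, taking $c=1,2,1$ for $z=0,1,2$ respectively.
\[
\begin{array}{c|l|l}
z&\text{from \eqref{eq:c}}&\text{from \eqref{eq:b}}\\ \hline
0&\psi_{12}=-\psi_{11}&\psi_{12}=-\omega\psi_{11}\\
1&\psi_{12}=\omega^2\psi_{11}&\psi_{12}=\omega\psi_{11}\\
2&\psi_{12}=-\omega^2\psi_{11}&\psi_{12}=-\psi_{11}
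\end{array}
\]
Each row forces all four values $\psi_{ce}$ to vanish, a contradiction.

\emph{Case 3: $\gamma$ is a cyclic walk in $\{1,2\}$.} All such walks have the same total depth, and we show that $\psi$ vanishes on all of them. Equation \eqref{eq:b} gives
\begin{equation}\label{eq:wall}
\psi(1,2,2)=-\psi(1,1,2).
\end{equation}
Consider a segment $(1,c,e,2)$, and now write $\psi_{ce}=\psi(1,c,e,2)$. By \eqref{eq:wall} we have $\psi_{22}=-\psi_{12}=\psi_{11}$. Equation \eqref{eq:c} with $v=0$ reads
\[\omega^2\psi_{11}+\psi_{12}-\psi_{21}+\omega\psi_{22}=0,\]
so $\psi_{21}=-2\psi_{11}$.

Let $y_1=waa$ and $y_2=wab$ be the upper neighbors of the vertex $1$, and put $\chi_g=\psi(1,y_g,1,2)$. Equations \eqref{eq:a} and \eqref{eq:b} give
\[\chi_1+\chi_2=-\psi_{11}-\psi_{21},\qquad \omega\chi_1+\omega^2\chi_2=\psi_{21},\]
and hence $\omega^2\chi_1+\omega\chi_2=\psi_{11}$. Equation \eqref{eq:c} with $v=1$ now reads
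\[0=\psi_{22}+\omega\psi_{21}+\omega(\omega^2\chi_1+\omega\chi_2)=(1-\omega)\psi_{11}.\]
So all the $\psi_{ce}$ vanish.

If two opposite entries of our cyclic walk differ, then one of its halves runs from $1$ to $2$, so $\psi$ vanishes on it. Up to rotation, the remaining walks are $112112$, $122122$, $111111$ and $222222$. Equation \eqref{eq:wall} relates each of the first two to a walk already treated. For a constant walk $cccccc$, use \eqref{eq:c} with $v=0$ and $x=z=c$. The constant walk has coefficient $f(0,c,c)^3=1$, and all the other terms are known to vanish. \qed

\subsection*{Proof of Proposition \ref{prop:propagate} (Propagation)}

Bend strands on the right so that $R:\one\to X^6$. The morphisms $\cap_iR$, $m_iR$ and $m_iH_{i+1}R$ are combinations of diagrams with at most five boundary points and at most $13$ vertices, and $F$ kills them. By Lemma \ref{lem:small} and Proposition \ref{prop:five}, they are zero in $\cA$. Thus $R$ is primitive in every $W_6(x,x)$.

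By Proposition \ref{prop:vanish}(1), $R$ vanishes on all closed walks with $x_0=\emp$. These include all closed walks with $x_1=*$, so $F(\rho R)=0$. The same argument therefore applies to $\rho R$, and in turn to every rotation of $R$. Proposition \ref{prop:vanish}(2) gives $R=0$ in $\cG$. \qed

\section{Diagrams with any number of boundary points}

\begin{defn}
Fix $j_1,j_2,j_3$ as in Theorem \ref{thm:six}. The category $\cQ_\omega$ is the quotient of $\cA$ by the relations \eqref{eq:six}.
\end{defn}

By Theorem \ref{thm:six}, both the functor to $\cG$ and the functor $F$ descend to $\cQ_\omega$. We extend $F$ to $\overline\cQ_\omega$.

Call $\cap_i$ and $m_i$ \emph{lowering} operators, and $\cup_i$ and $s_i$ \emph{raising} operators. A \emph{monomial} is a composable string of these operators and the $H_i$. Monomials span all the morphism spaces. The \emph{width} of a monomial is the largest $n$ for which it passes through $X^n$, counting its source and target. A \emph{peak} is a substring $LhU$, where $U$ is raising, $L$ is lowering, and $h$ is a possibly empty product of the $H_i$. Theorem \ref{thm:main} will follow from the next two propositions.

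\begin{prop}[Evaluation]\label{prop:eval}
Every morphism in $\cQ_\omega$ is a linear combination of monomials without peaks.
\end{prop}

\begin{prop}[Semisimplicity]\label{prop:ss}
The functor $F:\overline\cQ_\omega\to\cV$ is an equivalence of linear categories.
\end{prop}

\subsection*{Proof of Proposition \ref{prop:eval} (Evaluation)}

We show that a peak $LhU$ of width $n$ is a combination of monomials of width less than $n$. This suffices, by induction on the largest width of a peak and the number of peaks of that width.

We use induction on the length of $h$. By \eqref{eq:eleven}, $\cJ$ is spanned by monomials
\begin{equation}\label{eq:J}
h'U'gL'h'',
\end{equation}
where $U'$ is raising, $L'$ is lowering, $g$ has width at most two, and $h',h''$ are products of at most one $H_i$ each. So exchanging consecutive factors $H_l$ and $H_{l+1}$ of $h$ produces error terms made of two shorter peaks joined by a monomial of width less than $n$. These are covered by induction. We may therefore reorder $h$ freely. In the same way the square relation removes repeated factors, so we may assume the factors of $h$ are distinct.

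Let $L$ act on strands $i,i+1$. If $|l-i|\ge2$, then $H_l$ slides past $L$. Also $m_iH_i=0$ and $\cap_iH_i=\cap_i$, while $\cap_iH_{i\pm1}$ is a multiple of a product of two merges. So a factor $H_l$ allows us to shorten the peak, unless $L=m_i$ and $l=i\pm1$. The reflected statement holds for $U$.

Suppose $h$ is empty. If $L$ and $U$ share no strand, they slide past each other. If they share one strand, $LU$ is a multiple of an identity, a merge, a split, or an $H_l$ on $n-1$ strands. If they share two, a face relation applies. In each case the width drops.

Otherwise $L=m_i$, $U=s_j$, and every factor $H_l$ of $h$ has $|l-i|=|l-j|=1$. There are three possibilities.
\begin{enumerate}
\item The peak is $m_iH_{i\pm1}s_i$. It contains a triangle, so it is zero.
\item The peak is a translate of $m_2H_1H_3s_2$. It contains a square, and the square relation rewrites it in terms of $H_1H_2$, $H_2H_1$, $s_1m_2$ and $s_2m_1$.
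\item The peak is a translate of $m_1H_2s_3$ or $m_3H_2s_1$, and \eqref{eq:six} applies.
\end{enumerate}
In the last two cases a monomial of width four is replaced by monomials of width three. \qed

\subsection*{Proof of Proposition \ref{prop:ss} (Semisimplicity)}

Every vertex occurs in some $F(X^n)$, so it suffices to show that $F$ is bijective on each $\Hom(X^k,X^l)$. We use induction on $k+l$, following the pattern of Wenzl's argument for Brauer algebras \cite{W}. By Proposition \ref{prop:eval}, $\End(\one)$ and $\End(X)$ are spanned by their identities, and $\Hom(X,\one)=0$. This settles $k+l\le2$.

Assume the claim for $k+l\le2n$, where $n\ge1$. Call an object \emph{old} if it is a summand of a sum of objects $X^k$ with $k\le n$. Then $F$ is an equivalence between old objects and graded spaces supported at depth at most $n$.

A vertex $x$ of depth $k\le n$ is reached from $*$ by a unique walk of length $k$. Let $e_x\in\End(X^k)$ be the idempotent which projects onto this walk, and let $X_x$ be its image. For a word $w=w_1\cdots w_{n-1}$, of depth $n$, we have
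\begin{equation}\label{eq:top}
e_w\End(X^n)=\mathbb Ce_w,\qquad H_ie_w=e_wH_i=\lambda_{w_i}e_w .
\end{equation}
There are no nonzero morphisms in either direction between $X_w$ and $X^k$ for $k<n$.

\emph{The case $k+l=2n+1$.} We must show that $F$ is bijective on $\Hom(X_v\otimes X,X_w)$ for vertices $v,w$ of depth at most $n$. If either has depth less than $n$, this is known by induction. So let both have depth $n$.

A monomial passing through $X^k$ with $k<n$ is killed by $e_w$. Hence, by Proposition \ref{prop:eval} and \eqref{eq:top}, our space is spanned by the morphisms $e_wm_ih(e_v\otimes1)$, where $h$ is a product of $H_1,\dots,H_n$. We claim that each of these is a multiple of
\[t=e_wm_n(e_v\otimes1),\]
and we use induction on the length of $h$.

Reordering $h$, or removing a repeated factor, produces error terms as before. In an error term of the form \eqref{eq:J}, everything applied after $L'$ is a morphism into $X_w$ from $X^n$ or $X^{n-1}$. It is therefore a multiple of $e_w$, or zero. So the error terms have our standard form with a shorter $h$, and we may assume that the factors of $h$ are distinct and in any order we like.

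The $H_l$ with $l<n$ act on $e_v\otimes1$ by scalars, which leaves $h=1$ or $h=H_n$. For $i<n$ we have $m_i(e_v\otimes1)=0$, and this handles $h=1$. For $h=H_n$, note that $m_iH_n=H_{n-1}m_i$ if $i\le n-2$, that $m_{n-1}H_n$ is proportional to $m_nH_{n-1}$, and that $m_nH_n=0$. This proves the claim.

Since $m_n$ commutes with $H_1,\dots,H_{n-2}$, equation \eqref{eq:top} shows that $t=0$ unless $v$ and $w$ agree except possibly in their last letter, that is, unless $v\sim w$. If $v\sim w$, the shortest walks to $v$ and $w$ have the same penultimate vertex $u$, and $F(t)$ has the nonzero entry $\mu_vf(u,v,w)$. On the other side, $\Hom_\cV(F(X_v\otimes X),F(X_w))$ is one dimensional if $v\sim w$ and zero otherwise. So $F$ is bijective.

\emph{The case $k+l=2n+2$.} We now know that $F$ is bijective on morphisms in both directions between $X^{n+1}$ and old objects. Choose an old object $Z$ such that $F(Z)$ is the part of $F(X^{n+1})$ at depth at most $n$. Lifting the inclusion and the projection gives $X^{n+1}\cong Z\oplus Y$, with no nonzero morphisms in either direction between $Y$ and old objects.

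By Proposition \ref{prop:eval}, $\End(Y)$ is generated by the images of $H_1,\dots,H_n$. These commute by \eqref{eq:six}, and satisfy $H_i^2-H_i+1=0$ by \eqref{eq:face}. So $\dim\End(Y)\le2^n$. Now $F(Y)$ is a sum of $2^n$ lines, one for each word $w$ of length $n$, on which the $H_i$ have the distinct joint eigenvalues $(\lambda_{w_i})_i$. Thus $\End(Y)$ maps onto $\End_\cV(F(Y))\cong\mathbb C^{2^n}$, and the map is bijective. \qed

\subsection*{Proof of Theorem \ref{thm:main}}

By Proposition \ref{prop:ss}, $\overline\cQ_\omega$ is semisimple, with simple objects $X_*=\one$ and the $X_w$, and with fusion graph $\Gamma$. Semisimplicity implies nondegeneracy, so $\cQ_\omega$ is a twisted trivalent category.

Closing $e_w$ on the right and evaluating at $*$ gives $\dim X_w=\mu_w/\mu_*=-\mu_w$. Rotation through $\pi$ sends $H_i\in\End(X^n)$ to $H_{n-i}$, and preserves the ideal of morphisms which factor through lower powers of $X$. By \eqref{eq:top}, duality therefore reverses words.

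Finally, $\dim\Hom(\one,X^n)$ counts closed walks at $*$. A word has one step down in depth, two steps up, and two level steps, except that $\emp$ has only one level step. So the generating function is
\[\Bigl(1-\frac{t^2}{1-t-2t^2g}\Bigr)^{-1},\qquad\text{where } g=1+2tg+2t^2g^2 .\]
Solving for $g$ gives $1-t-2t^2g=(1+r)/2$, and the formula follows. \qed

\section{Fusion rules}

Let $[w]$ be the class of $X_w$ in the Grothendieck ring. Extend this notation additively to $\mathbb Z\langle a,b\rangle$, so that inside a bracket $1$ denotes the empty word. Put $\sigma=a+b$.

\begin{thm}\label{thm:fusion}
For all words $u,v$ and letters $c,e$,
\begin{gather*}
[\emp][\emp]=\one+[1+\sigma],\\
[uc][\emp]=[u(1+\sigma+c\sigma)],\qquad [\emp][ev]=[(1+\sigma+\sigma e)v],\\
[uc][ev]=[uP_{ce}v]+\delta_{ce}[u][v],
\end{gather*}
where
\[P_{ce}=\begin{cases}c\sigma c+cc+ab+ba+c&\text{if }c=e,\\ c\sigma e+ce+aa+bb+a+b+1&\text{if }c\ne e.\end{cases}\]
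\end{thm}

\begin{proof}
The products with $[\emp]$ are read off from $\Gamma$ and duality.

The multiplicity of $X_y$ in $X_x\otimes X_w$ is the rank of $e_w$ on $W_n(x,y)$, where $n$ is the depth of $w$. We claim that the image of $e_w$ is the whole joint eigenspace on which each $H_i$ acts by $\lambda_{w_i}$. A vector in this eigenspace is killed by all lowering operators, because $m_iH_i=0$ and $\cap_iH_i=\cap_i$. Writing $e_w$ in terms of monomials without peaks, we see that it acts on the eigenspace by a scalar independent of $x$ and $y$. Taking $x=*$ and $y=w$ shows that the scalar is $1$. This proves the claim. In particular, Proposition \ref{prop:spec} gives $[c][\bar c]=[P_{c\bar c}]$.

Let $\Gamma_u$ be the set of words beginning with $u$. Prefixing $u$ identifies $\Gamma_\emp$ with $\Gamma_u$ and multiplies $\mu$ and $f$ by $\mu_u$, so it preserves the matrix entries \eqref{eq:H}. The only walk of length two in $\Gamma_u$ whose image under $H$ involves a vertex outside $\Gamma_u$ is $(u,u,u)$, and the resulting condition on an eigenvector is that walks with this segment have coefficient zero. Hence prefixing $u$ identifies the joint eigenvectors supported on walks in $\Gamma_\emp$ with those supported on walks in $\Gamma_u$.

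Next we show that a joint eigenvector in $W_n(uc,y)$ on which $H_1$ acts by $\lambda_{\bar c}$ is supported on walks in $\Gamma_u$. If not, let $k$ be the earliest time at which a walk in its support leaves $\Gamma_u$. Then $k\ge2$. Fixing the tail $(x_k,\dots,x_n)$ of that walk gives a nonzero joint eigenvector in $W_k(uc,x_k)$. Its walks stay in $\Gamma_u$ until the last step and have $x_{k-1}=u$. Since $m_{k-1}$ kills it, none of them has $x_{k-2}=u$.

Now delete the prefix $u$ and replace $x_k$ by $*$. By the identification above and Proposition \ref{prop:spec}(1), the result is a joint eigenvector in $W_k(c,*)$ with the same eigenvalues. So $\one$ occurs in $X_c\otimes X_w$ for some word $w$ beginning with $\bar c$. This is impossible, because $X_c$ is self-dual.

It follows that $[uc][\bar cv]$ is obtained from $[c][\bar cv]$ by prefixing $u$ to each word. By duality, $[c][\bar cv]$ is obtained from $[c][\bar c]$ by appending $v$. This proves the formula for $e\ne c$.

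For $e=c$ we use induction on the length of $v$. With $\theta=1+\sigma+\sigma^2$ we have $\sum_eP_{ce}=(1+c)\theta$ and $\sum_cP_{ce}=\theta(1+e)$. So it suffices to prove
\begin{equation}\label{eq:sum}
[uc][\sigma v]=[u(1+c)\theta v]+[u][v].
\end{equation}
Expand $[uc][\emp][v]$ in two ways. For $v=\emp$ this gives
\[[uc][\sigma]=[u(1+c)(2+2\sigma+\sigma^2)]+[u][\emp]-[u(1+c)(1+\sigma)],\]
which is \eqref{eq:sum}. For $v=gv'$, with $g$ a letter, it gives
\[[uc][\sigma v]=[u(1+c)\sigma][gv']+[u][v]-[uc][v']-[uc][\sigma v'].\]
By induction the first product on the right is $[u(1+c)\theta(1+g)v']+[u(1+c)][v']$, and the last is $[u(1+c)\theta v']+[u][v']$. Substituting these gives \eqref{eq:sum}.
\end{proof}

We finish by comparing $\cQ_\omega$ with the familiar sources of tensor categories. Let $\mathfrak K$ be the smallest class of semisimple pivotal categories over $\mathbb C$, with simple unit, which has the following two properties.
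\begin{itemize}
\item It contains those which are fusion, are unitary, or have a commutative Grothendieck ring. (The last condition covers all braided categories.)
\item It is closed under Galois conjugation, full tensor subcategories, group graded extensions, Deligne products and free products.
\end{itemize}

\begin{thm}\label{thm:exotic}\mbox{}
\begin{enumerate}
\item The Grothendieck ring of $\overline\cQ_\omega$ is the free associative ring on the classes $[a^k]$, $k\ge0$.
\item The Drinfeld center of $\overline\cQ_\omega$ is $\mathrm{Vec}$.
\item No category in $\mathfrak K$ has a full tensor subcategory equivalent to $\overline\cQ_\omega$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Filter the ring by depth. By Theorem \ref{thm:fusion}, the associated graded product is $[u][v]=[u\sigma v]$. Each monomial in $a$ and $\sigma$ has a unique expression $a^{k_0}\sigma a^{k_1}\cdots\sigma a^{k_l}$, and these monomials form a basis of $\mathbb Z\langle a,b\rangle$. So the associated graded ring is free on the $[a^k]$, and hence so is the ring itself.

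(2) The center of this free ring is $\mathbb Z$, so a central object has the form $V\otimes\one$ for a vector space $V$. Its half-braiding with $X$ is some $g\in GL(V)$. Naturality with respect to $m$ gives $g^2=g$, so $g=1$.

(3) The argument in (2) also shows that the identity functor of $\overline\cQ_\omega$ has no nontrivial monoidal automorphism. So its pivotal structure is unique, and any full embedding preserves dimensions. We follow the definition of $\mathfrak K$, treating $\omega$ and $\bar\omega$ together.

The Grothendieck ring is noncommutative by (1). For a simple object $Y$, the number $\dim Y\dim Y^*$ is positive in any unitary category, and also in any pivotal fusion category \cite[Theorem 2.3]{ENO}. For $Y=X_a$ it equals $\omega^2$. This deals with the initial members of $\mathfrak K$.

Galois conjugation permutes $\cQ_\omega$ and $\cQ_{\bar\omega}$, and full subcategories need no argument. In a graded extension $X$ must have trivial degree, since $X\subset X^2$.

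In a Deligne product we have $X=Y_1\boxtimes Y_2$, with each $Y_i$ simple and self-dual and $Y_i\subset Y_i^2$. Then $11=\prod_i\dim\Hom(\one,Y_i^5)$. If $Y_i\ne\one$, then $Y_i^2\supset\one\oplus Y_i$, so the corresponding factor is at least $3$. Since $11$ is prime, some $Y_i$ is trivial, and $X$ lies in one of the two categories.

In a free product, the simple objects are the alternating words in nontrivial simple objects of the two factors. Since $X$ is self-dual, it is an alternating word $UYU^*$ with a single middle letter $Y$. If $U$ is invertible, conjugating by $U$ embeds $\overline\cQ_\omega$ in one factor. Otherwise write $U^*U=\one\oplus W$ with $W\ne0$, and $Y^2=\one\oplus Y'$. Then
\[X^2=UU^*\oplus UY'U^*\oplus UYWYU^* .\]
The summands of these three terms are words which are respectively shorter than, as long as, and longer than $X$. Since $X^2=\one\oplus X\oplus X_a\oplus X_b$, we must have $Y'=Y$ and $UU^*=\one\oplus X_c$ for a letter $c$. Taking dimensions gives $-1=(1+\lambda_c)\dim Y$ and $(\dim Y)^2=1+\dim Y$. The second equation makes $\dim Y$ real, which contradicts the first.
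\end{proof}

\section{Prospects}

The formula \eqref{eq:f} is short, but we know no conceptual reason why it works. Three questions seem natural.
\begin{itemize}
\item Is $\cQ_\omega$ sporadic, or do other weighted trees of complete graphs carry similar state sums? By \cite{MPS} it has no deformation among twisted trivalent categories with the same dimensions.
\item What are the module categories of $\overline\cQ_\omega$? In particular, does it have a fiber functor?
\item The fusion graph of the twisted Haagerup category is a single triangle with a loop and a leaf at each vertex. Is there one construction which produces both that category and $\cQ_\omega$?
\end{itemize}

\begin{thebibliography}{GMPPS}

\bibitem[BMPS]{BMPS} S.~Bigelow, K.~Morrison, E.~Peters and N.~Snyder, \emph{Constructing the extended Haagerup planar algebra}, Acta Math. \textbf{209} (2012), 29--82.

\bibitem[ENO]{ENO} P.~Etingof, D.~Nikshych and V.~Ostrik, \emph{On fusion categories}, Ann. of Math. \textbf{162} (2005), 581--642.

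\bibitem[GSY]{GSY} T.~Gannon, A.~Schopieray and H.~Yadav, \emph{On Haagerup--Izumi fusion categories}, arXiv:2609.25185.

\bibitem[GMPPS]{GMPPS} P.~Grossman, K.~Morrison, D.~Penneys, E.~Peters and N.~Snyder, \emph{The Extended Haagerup fusion categories}, arXiv:1810.06076.

\bibitem[HSS]{HSS} N.~Harman, A.~Snowden and N.~Snyder, \emph{The Delannoy category}, arXiv:2211.15392.

\bibitem[Hu]{Hu} T.-C.~Huang, \emph{Cyclic Haagerup--Izumi fusion categories at every odd order}, arXiv:2609.15986.

\bibitem[J]{J} V.~F.~R.~Jones, \emph{The planar algebra of a bipartite graph}, in Knots in Hellas '98, World Scientific, 2000, 94--117.

\bibitem[K]{K} G.~Kuperberg, \emph{The quantum $G_2$ link invariant}, Internat. J. Math. \textbf{5} (1994), 61--85.

\bibitem[MPS]{MPS} K.~Morrison, E.~Peters and N.~Snyder, \emph{Categories generated by a trivalent vertex}, Selecta Math. (N.S.) \textbf{23} (2017), 817--868; arXiv:1501.06869.

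\bibitem[P]{P} E.~Peters, \emph{A planar algebra construction of the Haagerup subfactor}, Internat. J. Math. \textbf{21} (2010), 987--1045.

\bibitem[PD]{PD} \emph{Planar Delannoy categories}, arXiv:2612.12652.

\bibitem[W]{W} H.~Wenzl, \emph{On the structure of Brauer's centralizer algebras}, Ann. of Math. \textbf{128} (1988), 173--193.

\end{thebibliography}

\end{document}
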